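\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ra}{\rightarrow}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Isoperimetric inequalities for minimal submanifolds]{Almost optimal isoperimetric inequalities for minimal submanifolds in any codimension in Cartan-Hadamard manifolds}
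\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma^m$ be a compact minimal submanifold, of any dimension and codimension, in a complete, simply connected manifold of non-positive sectional curvature. We show that $\Sigma$ satisfies the Euclidean isoperimetric inequality up to an absolute factor:
$|\partial\Sigma|^m\geq \frac{\sqrt\pi}{e}\,m^m\omega_m|\Sigma|^{m-1}$.
In particular, the area of $\partial \Sigma$ is at least $\max\{0.92,\,1-0.43/m\}$ times the boundary area of a flat $m$-ball of the same volume. We do not assume that $\Sigma$ is area minimising, stable or orientable, and the estimate extends to integral varifolds with finite first variation. It gives the Michael-Simon and Hoffman-Spruck Sobolev inequalities with a constant that is optimal up to a factor $1+O(1/m)$. The proof localises the area measure by Gaussian observations in moving normal coordinates, and bounds the rate of localisation from below by testing the first variation with a barycentre map.
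\end{abstract}

\maketitle

\section{Introduction}

Let $\omega_m$ be the volume of the unit ball in $\R^m$, $m \geq 2$. A problem going back to Carleman \cite{Carleman} asks whether every compact $m$-dimensional minimal submanifold $\Sigma$ obeys the same isoperimetric inequality as a domain in $\R^m$, namely
\begin{equation}\label{eq:iso}
|\partial \Sigma|^m\geq m^m\omega_m\,|\Sigma|^{m-1}.
\end{equation}
Carleman treated minimal disks in Euclidean space. Surfaces of higher topology were handled under connectedness assumptions on the boundary by Li-Schoen-Yau \cite{LSY} and Choe \cite{Choe}, among others. In low codimension the problem was solved by Brendle \cite{Brendle}.

\begin{theorem}[Brendle]
Let $\Sigma^m$ be a compact submanifold of $\R^{m+2}$ with mean curvature vector $\bfH$. Then
\begin{equation}\label{eq:MS}
\Big(|\partial \Sigma|+\int_\Sigma|\bfH|\Big)^m\geq m^m\omega_m\,|\Sigma|^{m-1}.
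\end{equation}
\end{theorem}

One expects that neither the codimension nor the flatness of the ambient space matters here. We write $\mathcal{CH}(n)$ for the class of $n$-dimensional Cartan-Hadamard manifolds, that is, of complete, simply connected Riemannian manifolds with non-positive sectional curvatures.

\smallskip
{\bf Conjecture:} Inequality \eqref{eq:MS} holds for every compact immersed submanifold $\Sigma^m$ of every $(M,g)\in\mathcal{CH}(n)$, $2\leq m\leq n$.
\smallskip

For $m=n$ this is the Cartan-Hadamard conjecture. It was proved for $n=2,3,4$ by Weil \cite{Weil}, Kleiner \cite{Kleiner} and Croke \cite{Croke}, recently for $n\leq 9$ by Chen-Ghomi-Wang \cite{CGW}, and in all dimensions by OpenAI \cite{OAI1}, see also \cite{ADNR}. For $m<n$, inequality \eqref{eq:iso} is known if $\Sigma$ is \emph{area minimising}. This is due to Almgren \cite{Almgren} in Euclidean space, to Schulze \cite{Schulze} for $m=3$ in Cartan-Hadamard manifolds, and to OpenAI \cite{OAI2} and Lytchak \cite{Lytchak} for all $m$ in CAT(0) spaces. These arguments deform the boundary and produce a filling of small volume. They give no bound on the volume of a minimal submanifold which does not minimise.

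For general submanifolds, an inequality of the form \eqref{eq:MS} with a non-optimal constant is due to Allard \cite{Allard} and Michael-Simon \cite{MichaelSimon} in Euclidean space, and to Hoffman-Spruck \cite{HoffmanSpruck} in Cartan-Hadamard manifolds. The Hoffman-Spruck lower bound for $|\partial\Sigma|$ is smaller than the conjectured one by a factor exponential in $m$. Better constants are available in Euclidean space, see \cite{Castillon, Brendle}, but their proofs use the linear structure. More is known on the level of $L^2$. Sharp Sobolev and logarithmic Sobolev inequalities involving $|\nabla f|^2$ and $|\bfH|^2$ have been obtained in \cite{OAI1, CaseMengesha, ChenMa}, and asymptotically sharp $L^p$-Sobolev inequalities for Euclidean minimal submanifolds in \cite{BKM}. Such inequalities do not control the area of the boundary.

Our main result establishes the conjecture up to an absolute factor, in all dimensions and codimensions. We state it for varifolds. We write $\|V\|$ for the weight measure of a varifold $V$ and $\|\delta V\|$ for the total variation measure of its first variation, see \cite{Simon}.

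\begin{theorem}\label{thm:main}
Let $(M,g)\in\mathcal{CH}(n)$ and $2\leq m\leq n$. Let $V$ be a rectifiable $m$-varifold in $M$ with compact support, finite first variation, and multiplicity at least one almost everywhere. Then
\begin{equation}\label{eq:main}
\|\delta V\|(M)^m\geq c_m\, m^m\omega_m\,\|V\|(M)^{m-1},
\end{equation}
where
\begin{equation}\label{eq:cm}
c_m=\frac{(2\pi e)^{m/2}}{\omega_m}\,(m+2)^{-\frac{m(m+2)}{2(m+1)}}>\frac{\sqrt\pi}{e}=0.652\ldots
\end{equation}
In particular, every compact immersed submanifold $\Sigma^m$ of $M$ satisfies
\begin{equation}\label{eq:main.smooth}
|\partial \Sigma|+\int_\Sigma|\bfH|\geq c_m^{1/m}\, m\,\omega_m^{1/m}\,|\Sigma|^{\frac{m-1}{m}}.
\end{equation}
\end{theorem}

One has $c_2=0.856\ldots$ and $c_m^{1/m}>\max\{0.92,\,1-0.43/m\}$ for all $m$, see \S\ref{sec:constant}. Flat balls show that $c_m$ cannot be replaced by a number larger than $1$. Thus Theorem \ref{thm:main} determines the best constant in \eqref{eq:main.smooth} up to a factor $1+O(1/m)$, uniformly in the codimension and in $M$. The same follows for the associated functional inequalities.

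\begin{corollary}\label{cor:sobolev}
Let $\Sigma^m$ be a compact immersed submanifold of $(M,g)\in\mathcal{CH}(n)$. Every smooth function $f\geq 0$ on $\Sigma$ satisfies
\begin{equation}\label{eq:sobolev}
\int_\Sigma\big(|\nabla f|+f|\bfH|\big)+\int_{\partial\Sigma}f\geq m\,(c_m\omega_m)^{1/m}\Big(\int_\Sigma f^{\frac m{m-1}}\Big)^{\frac{m-1}m}.
\end{equation}
If $\Sigma$ is minimal and $f$ vanishes on $\partial\Sigma$, then the symmetric decreasing rearrangement $f^*$ of $f$ on $\R^m$ satisfies
\begin{equation}\label{eq:PS}
\|\nabla f\|_{L^p(\Sigma)}\geq c_m^{1/m}\,\|\nabla f^*\|_{L^p(\R^m)}\qquad\text{for all }1\leq p<\infty .
\end{equation}
\end{corollary}

By \eqref{eq:PS}, the Euclidean $L^p$-Sobolev inequalities and the Faber-Krahn inequality hold on all minimal submanifolds of Cartan-Hadamard manifolds, with constants that are optimal up to a factor $1+O(1/m)$.

\begin{remark}
We do not obtain the conjectured constant $c_m=1$. The loss occurs in Proposition \ref{prop:error}, whose proof is not sharp for a flat ball.
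\end{remark}

We now describe the idea of the proof. Let $x$ be a uniformly distributed random point of $\Sigma$. An observer tries to locate $x$ by repeated noisy measurements. At time $t$ the observer computes the barycentre $p_t\in M$ of the conditional law of $x$, and then sees the normal coordinates of $x$ about $p_t$, perturbed by Gaussian noise. The information about $x$ grows at the rate $D(t)/2$, where $D(t)=\E\, d(x,p_t)^2$. Normal coordinates do not increase distances, and $\Sigma$ is Euclidean at small scales. This limits the total information and gives
\begin{equation}\label{eq:intro.1}
\frac12\int_0^T D(t)\,dt\leq\log|\Sigma|+\frac m2\log\frac T{2\pi e}+o(1)\qquad\text{as }T\ra\infty .
\end{equation}
A lower bound for $D$ is therefore a lower bound for the volume of $\Sigma$.

To bound $D(t)$ we take barycentres a second time. Let $b(x)$ be the barycentre of the law of $p_t$ given $x$, and let $X(x)=-\exp_x^{-1}b(x)$. Non-positive curvature gives
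\begin{equation}\label{eq:intro.2}
tD(t)\geq \E\big[t|X|^2+|db|^2\big]\qquad\text{and}\qquad \Div_\Sigma X\geq m-\sqrt m\,|db| .
\end{equation}
If $\Sigma$ is closed and $|\bfH|\leq h$, then $\E \Div_\Sigma X\leq h\,\E|X|$, and \eqref{eq:intro.2} yields $D(t)\geq m^2/(mt+h^2)$. In the isoperimetric problem, however, the first variation is only a measure, and it may sit exactly where $|X|$ is large. To rule this out we first pass to a piece of $\Sigma$ which almost minimises the isoperimetric ratio. Such a piece satisfies the same weighted trace inequalities as a Euclidean ball. Applied to the scalar function $|X|$, they cost the derivative of $b$ in one direction only, out of $m$. This is why the loss in \eqref{eq:main} stays bounded as $m\ra\infty$. The second fundamental form of $\Sigma$ never enters, and no regularity of the piece is needed.

Several ingredients are borrowed from elsewhere. Normal coordinates about a balanced centre are used as variations in \cite{OAI1}, in the spirit of Hersch's trick and of Frank-Lieb \cite{FrankLieb}. The observation scheme is a curved version of Eldan's stochastic localisation \cite{Eldan}. The relation between information and mean square error goes back to de Bruijn's identity \cite{Stam} and to Guo-Shamai-Verd\'u \cite{GSV}. In Euclidean space, the first inequality in \eqref{eq:intro.2} is the Cram\'er-Rao inequality for a biased estimator, which was optimised over the bias in \cite{BenHaimEldar}. We differentiate the barycentre as in Besson-Courtois-Gallot \cite{BCG}. Lemma \ref{lem:replace} is an adaptive form of the entropic Kneser-Poulsen theorem of Aishwarya-Li \cite{AishwaryaLi}.

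\smallskip
{\bf Structure of the paper.} In \S\ref{sec:piece} we select the almost extremal piece and prove its trace inequality. In \S\ref{sec:loc} we construct the observation scheme. The lower bound for $D$ is proved in \S\ref{sec:error}, and the upper bound \eqref{eq:intro.1} in \S\ref{sec:small}. In \S\ref{sec:proof} we combine the two to prove Theorem \ref{thm:main} and Corollary \ref{cor:sobolev}. The appendix contains two standard facts about varifolds and the estimates for $c_m$.

\section{An almost extremal piece}\label{sec:piece}

Let $V\neq0$ be as in Theorem \ref{thm:main} and let $K=\spt \|V\|$. For a Borel set $E\subset M$ we put
$$|E|=\|V\|(E),\qquad P(E)=\|\delta(V\res E)\|(M),\qquad \cR(E)=\frac{P(E)}{|E|^{(m-1)/m}},$$
the last if $|E|>0$. Thus $P(E)\in[0,\infty]$ is the supremum of $\int_E\Div_VY\,d\|V\|$ over all smooth vector fields $Y$ with $|Y|\leq1$. In particular $P$ is lower semicontinuous under convergence in $L^1(\|V\|)$. By Lemma \ref{lem:allard}, $\cR$ is bounded from below by a positive constant.

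\begin{lemma}\label{lem:piece}
For every $\eps\in(0,1)$ there is a Borel set $\Omega$ with $|\Omega|>0$ and $\cR(\Omega)\leq \cR(M)$, such that every Borel set $E\subset\Omega$ satisfies
\begin{equation}\label{eq:piece}
P(E)\geq P(\Omega)\big(a^{\frac{m-1}m}-2\eps(1-a)\big),\qquad a=|E|/|\Omega| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\cR_\eps(E)=\cR(E)|E|^{-\eps}$. Write $E\preceq E'$ if $E\subset E'$, $|E|>0$ and $\cR_\eps(E)\leq\cR_\eps(E')$. This relation is transitive. Since $\cR$ has a positive lower bound, so has $|E|$ among all $E\preceq M$. Starting with $E_0=M$, choose $E_{i+1}\preceq E_i$ with
$$|E_{i+1}|\leq\inf\{|E|:E\preceq E_i\}+2^{-i},$$
and let $\Omega=\bigcap_iE_i$. Lower semicontinuity of $P$ gives $\Omega\preceq E_i$ for all $i$. In particular $\cR(\Omega)\leq\cR(M)$.

If $E\preceq\Omega$, then $|E|\geq|E_{i+1}|-2^{-i}$ for all $i$, so that $|E|=|\Omega|$. Hence all $E\subset\Omega$ satisfy $P(E)\geq P(\Omega)\,a^{\kappa+\eps}$, where $\kappa=(m-1)/m\in[\frac12,1)$. It remains to observe that
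$$a^\kappa-a^{\kappa+\eps}\leq\frac\eps\kappa\, a^\kappa\log (a^{-\kappa})\leq\frac\eps\kappa(1-a^\kappa)\leq2\eps(1-a).$$
\end{proof}

We fix $\eps$ and $\Omega$ until \S\ref{sec:proof}. Multiplying $g$ by a constant does not change $\cR$, so we may assume that
\begin{equation}\label{eq:normalisation}
(1+2\eps)P(\Omega)=m|\Omega| .
\end{equation}
Our goal is then to show that $|\Omega|\geq c_m\omega_m$. We set
$$W=V\res\Omega,\qquad \mu=\frac{\|W\|}{|\Omega|},\qquad\sigma=\frac{\|\delta W\|}{|\Omega|},\qquad h=\sigma(M)=\frac m{1+2\eps}.$$
So $\mu$ is a probability measure on $K$. We write $\nabla^W$ and $\Div_W$ for the gradient and the divergence along the approximate tangent planes of $W$. Every smooth vector field $Y$ on $M$ satisfies
\begin{equation}\label{eq:div}
\int\Div_WY\,d\mu\leq\int|Y|\,d\sigma .
\end{equation}

The following trace inequality is the only consequence of \eqref{eq:piece} that we need.

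\begin{lemma}\label{lem:trace}
Let $u=|X|$ for a smooth vector field $X$ on $M$, and set $\nabla^Wu=0$ on $\{u=0\}$. For all $\alpha,\gamma\geq0$, $t>0$ and $k\geq1$,
\begin{equation}\label{eq:trace}
\begin{split}
2\gamma\int u\,d\sigma&-\int\Big(\big(|\nabla^Wu|-\alpha\big)_+^2+tu^2\Big)d\mu\\
&\leq m\bigg(\frac{2\alpha\gamma}{m+k}+\frac{\gamma^2}{m+2k}+\frac{\gamma^2(m+k-1)^2}{(m+2k-2)\,t}\bigg).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
For $\ell>0$ let
$$r(\ell)=\mu(\{u\leq\ell\})^{1/m},\qquad G(\ell)=\int_{\{u\leq\ell\}}|\nabla^Wu|\,d\mu .$$
Suppose that the monotone function $G$ is differentiable at $\ell$. Take smooth functions $\chi_\eta:\R\ra[0,1]$ which equal $1$ on $(-\infty,\ell]$, vanish on $[\ell+\eta,\infty)$, and satisfy $|\chi_\eta'|\leq(1+\eta)/\eta$. Applying \eqref{eq:div} to $\chi_\eta(u)Y$, where $|Y|\leq 1$, and letting $\eta\ra0$, we get
$$P(\Omega\cap\{u\leq\ell\})\leq|\Omega|\big(\sigma(\{u\leq\ell\})+G'(\ell)\big).$$
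With $r=r(\ell)$, inequality \eqref{eq:piece} therefore gives
$$\sigma(\{u\leq\ell\})+G'(\ell)\geq h\big(r^{m-1}-2\eps(1-r^m)\big).$$
Since $0\leq r\leq1$, $k\geq 1$ and $(1+2\eps)h=m$, it follows that for a.e.~$\ell>0$
\begin{equation}\label{eq:trace.1}
\sigma(\{u>\ell\})\leq h-r^k\sigma(\{u\leq\ell\})\leq r^kG'(\ell)+m\big(1-r^{m+k-1}\big).
\end{equation}

To integrate this we introduce the rank of $u$. On $K\times(0,1)$, with the product $\bar\mu$ of $\mu$ and Lebesgue measure, define $\varrho\geq 0$ by
$$\varrho(x,w)^m=\mu(\{u<u(x)\})+w\,\mu(\{u=u(x)\}).$$
Then $\varrho^m$ is uniformly distributed on $(0,1)$, and $\{u>\ell\}=\{\varrho>r(\ell)\}$ up to a $\bar\mu$-null set. Hence
$$m\big(1-r(\ell)^{m+k-1}\big)=\int_{\{u>\ell\}}(m+k-1)\varrho^{k-1}\,d\bar\mu .$$
Moreover $r(\ell)^m=\mu(\{u<\ell\})$ for all but countably many $\ell$, so that
$$\int_0^\infty r(\ell)^kG'(\ell)\,d\ell\leq\int\varrho^k|\nabla^Wu|\,d\bar\mu .$$
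Integrating \eqref{eq:trace.1} over $\ell$ now yields
\begin{equation}\label{eq:trace.2}
\int u\,d\sigma\leq\int\Big(\varrho^k|\nabla^Wu|+(m+k-1)\varrho^{k-1}u\Big)d\bar\mu .
\end{equation}
Finally, we have the pointwise estimates
\begin{align*}
2\gamma\varrho^k|\nabla^Wu|-\big(|\nabla^Wu|-\alpha\big)_+^2&\leq2\alpha\gamma\varrho^k+\gamma^2\varrho^{2k},\\
2\gamma(m+k-1)\varrho^{k-1}u-tu^2&\leq t^{-1}\gamma^2(m+k-1)^2\varrho^{2k-2}.
\end{align*}
Together with \eqref{eq:trace.2} and $\int\varrho^p\,d\bar\mu=m/(m+p)$ for $p\geq 0$, they imply \eqref{eq:trace}.
\end{proof}

\section{Gaussian localisation}\label{sec:loc}

We use the curvature assumption through two standard comparison statements. For every $p\in M$, the smooth map $\log_p=\exp_p^{-1}:M\ra T_pM$ is $1$-Lipschitz, and
\begin{equation}\label{eq:hess}
\text{Hess}\,\tfrac12d(\,\cdot\,,p)^2\geq g .
\end{equation}
By \eqref{eq:hess}, for a compactly supported probability measure $\rho$ on $M$, the function $z\mapsto\int d(z,p)^2d\rho(p)$ has a unique minimum point $b$. This is the \emph{barycentre} of $\rho$, see \cite{Karcher}. It depends continuously on $\rho$, lies in every closed geodesic ball containing $\spt\rho$, and satisfies
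\begin{equation}\label{eq:bary}
\int\log_bp\,d\rho(p)=0,\qquad\int d(z,p)^2d\rho(p)\geq d(z,b)^2+\int d(b,p)^2d\rho(p)
\end{equation}
for all $z\in M$. We fix a smooth orthonormal frame on $M$ and use it to identify each $T_pM$ with $\R^n$.

Let $x$ be a random point with law $\rho$, and let $y$ be a random vector with conditional density $\pi(x,y)$ relative to some fixed measure. Their \emph{mutual information} is
$$I(x;y)=\E\log\frac{\pi(x,y)}{\int\pi(x',y)\,d\rho(x')}.$$
Factoring the joint density gives the chain rule
\begin{equation}\label{eq:chain}
I(x;y,y')=I(x;y)+I(x;y'\,|\,y).
\end{equation}
Here the last term is the mutual information of $x$ and $y'$ under their conditional law given $y$, averaged over $y$. All these quantities will be finite in our setting. For a bounded Borel map $F:K\ra\R^n$ we write
\begin{equation}\label{eq:var}
\Var_\rho F=\int\Big|F-\int F\,d\rho\Big|^2d\rho=\frac12\iint|F(x)-F(x')|^2\,d\rho(x)\,d\rho(x').
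\end{equation}

\begin{lemma}\label{lem:step}
Let $x$ have law $\rho$ on $K$, and let $Z$ be an independent standard Gaussian vector in $\R^n$. If $\diam F(K)\leq L$ and $0<s\leq L^{-2}$, then
$$\frac s2\Var_\rho F-s^2L^4\leq I\big(x;\sqrt sF(x)+Z\big)\leq\frac s2\Var_\rho F .$$
\end{lemma}

\begin{proof}
After a translation we have $\int F\,d\rho=0$ and $|F|\leq L$. Relative to the standard Gaussian measure $\Gamma$, the vector $y=\sqrt sF(x)+Z$ has conditional density
$$\pi(x,y)=\exp\big(\sqrt s\,\langle F(x),y\rangle-\tfrac s2|F(x)|^2\big).$$
Let $q(y)=\int\pi(x,y)\,d\rho(x)$. Then $I(x;y)=\frac s2\Var_\rho F-\int q\log q\,d\Gamma$, and
$$0\leq\int q\log q\,d\Gamma\leq\int q^2\,d\Gamma-1=\iint\big(e^{s\langle F(x),F(x')\rangle}-1\big)\,d\rho(x)\,d\rho(x')\leq s^2L^4 .$$
The last step uses $\int F\,d\rho=0$ and $e^a\leq1+a+a^2$ for $|a|\leq1$.
\end{proof}

We now define the observation scheme with step size $s>0$. Let $x$ have law $\mu$, and let $Z_1,Z_2,\ldots$ be standard Gaussian vectors in $\R^n$, independent of each other and of $x$. Let $p_0$ be the barycentre of $\mu_0=\mu$. For $j\geq1$ put
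$$y_j=\sqrt s\,\log_{p_{j-1}}x+Z_j ,$$
let $\mu_j$ be the conditional law of $x$ given $y_1,\ldots,y_j$, and let $p_j$ be the barycentre of $\mu_j$. Explicitly, for $y=(y_1,\ldots,y_j)$, the measure $\mu_j$ is proportional to $\pi_j(\,\cdot\,,y)\,\mu$, where
\begin{equation}\label{eq:density}
\pi_j(x,y)=\prod_{i=1}^j\exp\Big(\sqrt s\,\big\langle\log_{p_{i-1}}x,\,y_i\big\rangle-\frac s2\,\big|\log_{p_{i-1}}x\big|^2\Big).
\end{equation}
By induction, $p_j$ is a continuous function of $y_1,\ldots,y_j$, with values in a fixed closed ball containing $K$.

Having fixed these functions, we can read \eqref{eq:density} for every $x\in M$. It defines a probability density with respect to the standard Gaussian measure on $(\R^n)^j$, and we denote the corresponding expectation by $\E_x$. Under $\E_x$ the vectors $Z_i=y_i-\sqrt s\log_{p_{i-1}}x$ are independent and standard Gaussian. The density $\pi_j$ is smooth in $x$, and locally in $x$ each of its $x$-derivatives is bounded by a function of the form $Ce^{C|y|}$. So we may differentiate under the integral sign.

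\begin{lemma}\label{lem:fisher}
For $x\in M$ and $\xi\in T_xM$, let $S_j(\xi)$ be the derivative of $\log\pi_j(\,\cdot\,,y)$ in the direction $\xi$. Then $\E_x\big[S_j(\xi)^2\big]\leq js\,|\xi|^2$.
\end{lemma}

\begin{proof}
The points $p_i$ are functions of $y$ alone. Hence \eqref{eq:density} gives
$$S_j(\xi)=\sqrt s\,\sum_{i=1}^j\big\langle (d\log_{p_{i-1}})_x\,\xi,\,Z_i\big\rangle .$$
Under $\E_x$, the point $p_{i-1}$ is determined by $Z_1,\ldots,Z_{i-1}$. The summands are therefore orthogonal in $L^2$. Each has second moment at most $|\xi|^2$, since $\log_{p_{i-1}}$ is $1$-Lipschitz.
\end{proof}

We define the mean square error and the information after $j$ steps by
$$D_j=\E\,d(x,p_j)^2=\int\E_x\big[d(x,p_j)^2\big]\,d\mu(x),\qquad I_j=I(x;y_1,\ldots,y_j).$$
By \eqref{eq:bary} the map $\log_{p_j}$ has mean zero under $\mu_j$, so that $\E\Var_{\mu_j}\log_{p_j}=D_j$. Lemma \ref{lem:step} and \eqref{eq:chain} thus give
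\begin{equation}\label{eq:rate}
I_{j+1}-I_j\geq\frac s2D_j-s^2L^4\qquad\text{if }L\geq\diam K\text{ and }s\leq L^{-2}.
\end{equation}

\section{A lower bound on the mean square error}\label{sec:error}

For $t\geq0$ define $\lambda=\lambda(t)\geq0$ and $\Phi(t)$ by
\begin{equation}\label{eq:Phi}
t=\lambda(\lambda+m+2),\qquad\Phi(t)=\frac m{(\lambda+1)(\lambda+m+2)} .
\end{equation}
The function $\Phi$ is decreasing, and $\Phi(0)=m/(m+2)$ is the variance of the uniform measure on the unit ball of $\R^m$.

\begin{proposition}\label{prop:error}
For all $s>0$ and $j\geq1$ we have $D_j\geq\Phi(js)$.
\end{proposition}

\begin{proof}
Write $t=js$, $p=p_j$ and $S=S_j$. For $x\in M$ let $b(x)$ be the barycentre of the law of $p$ under $\E_x$, and put
$$X(x)=-\log_xb(x),\qquad u(x)=|X(x)|=d(x,b(x)),\qquad v(x)=\E_x\big[d(b(x),p)^2\big].$$
By \eqref{eq:bary},
\begin{equation}\label{eq:error.1}
D_j\geq\int(u^2+v)\,d\mu .
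\end{equation}

{\bf Claim 1:} The map $b:M\ra M$ is smooth, and its Hilbert-Schmidt norm satisfies $|db|^2\leq t\,v$.

The function $(x,z)\mapsto\frac12\E_x[d(z,p)^2]$ is smooth, and by \eqref{eq:hess} its Hessian $A$ in $z$ satisfies $A\geq\text{id}$. So $b$ is smooth by the implicit function theorem. Let $\zeta=\log_{b(x)}p$. Differentiating the equation $\E_x[\zeta]=0$ in the direction $\xi\in T_xM$ gives
$$A\,db(\xi)=\E_x\big[S(\xi)\,\zeta\big],\qquad\text{and hence}\qquad|db(\xi)|\leq\big|\E_x\big[S(\xi)\,\zeta\big]\big| .$$
Let $\zeta^1,\ldots,\zeta^n$ be the components of $\zeta$. By Lemma \ref{lem:fisher} and the Cauchy-Schwarz inequality, the linear functional $\xi\mapsto\E_x[S(\xi)\zeta^a]$ has squared norm at most $t\,\E_x[(\zeta^a)^2]$. Summing over $a$ proves the claim, because $\E_x[|\zeta|^2]=v$.

\smallskip
In particular $X$ is a smooth vector field on $M$.

{\bf Claim 2:} Let $\gamma\in[0,1]$ and $\alpha=1-\gamma$. Then $\mu$-almost everywhere
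\begin{equation}\label{eq:error.2}
t\,v\geq\big(|\nabla^Wu|-\alpha\big)_+^2+m(2\gamma-\gamma^2)-2\gamma\Div_WX .
\end{equation}

Let $x$ be a point at which $W$ has an approximate tangent plane, with orthonormal basis $e_1,\ldots,e_m$. Let $B$ be the Hessian of $\frac12d(\,\cdot\,,z)^2$ at $x$ for $z=b(x)$, and let
$$Q=(d\log_x)_{b(x)}\circ db_x:T_xM\ra T_xM .$$
Since $X(x)$ is the gradient of $\frac12d(\,\cdot\,,z)^2$ at $x$ for $z=b(x)$, we have $\nabla_\xi X=B\xi-Q\xi$. The operator $B$ is symmetric, and $B\geq\text{id}$ and $BX=X$. Therefore
\begin{equation}\label{eq:error.3}
\Div_WX\geq m-\sum_{i=1}^m\langle Qe_i,e_i\rangle ,
\end{equation}
and, if $u(x)>0$,
$$du(\xi)=\big\langle X/u,\,\xi-Q\xi\big\rangle=\big\langle X/u,\,\alpha \xi-(Q\xi-\gamma \xi)\big\rangle .$$
This implies
\begin{equation}\label{eq:error.4}
\big(|\nabla^Wu|-\alpha\big)_+^2\leq\sum_{i=1}^m|Qe_i-\gamma e_i|^2,
\end{equation}
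which is trivially true if $u(x)=0$. As $\log_x$ is $1$-Lipschitz, Claim 1 gives
$$t\,v\geq\sum_{i=1}^m|Qe_i|^2=\sum_{i=1}^m|Qe_i-\gamma e_i|^2+2\gamma\sum_{i=1}^m\langle Qe_i,e_i\rangle-m\gamma^2 .$$
Inserting \eqref{eq:error.3} and \eqref{eq:error.4} proves the claim.

\smallskip
We now combine \eqref{eq:error.1}, \eqref{eq:error.2}, \eqref{eq:div} and Lemma \ref{lem:trace}. For all $\gamma\in[0,1]$ and $k\geq1$ this yields
\begin{equation}\label{eq:error.5}
\frac{tD_j}m\geq2\gamma-\gamma^2-\frac{2\gamma(1-\gamma)}{m+k}-\frac{\gamma^2}{m+2k}-\frac{\gamma^2(m+k-1)^2}{(m+2k-2)\,t}.
\end{equation}
It remains to choose the parameters. With $\lambda=\lambda(t)>0$ we take $k=\lambda+2$ and abbreviate
$$q=m+k=\lambda+m+2,\qquad l=m+2k-2=q+\lambda=2q-m-2 .$$
Then $t=\lambda q$. We further take
$$\beta=\frac\lambda{\lambda+1},\qquad\gamma=\frac{q}{q-1}\,\beta .$$
Note that $\gamma\leq1$, since $\lambda+1\leq q$. The right hand side of \eqref{eq:error.5} becomes
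$$2\beta-\beta^2\bigg(1+\frac{(q-1)^2+m-1}{(l+2)(q-1)^2}+\frac q{l\lambda}\bigg).$$
As $l\leq2(q-1)$ and $m-1\leq q-1$, we have $l(m-1)\leq2(q-1)^2$. This says that the middle term in the bracket is at most $1/l$. So the bracket is at most $1+(\lambda+q)/(l\lambda)=1/\beta$. We conclude that $tD_j\geq m\beta$, which is the assertion.
\end{proof}

\section{Information at small scales}\label{sec:small}

In this section we bound $I_N$ from above. We first replace the moving normal coordinates by a fixed map. For a bounded Borel map $\Psi:K\ra\R^n$ and $T>0$ let
$$J_\Psi(T)=I\big(x;\sqrt T\,\Psi(x)+Z\big),$$
where $x$ has law $\mu$ and $Z$ is an independent standard Gaussian vector. We call $\Psi$ \emph{expanding} if $|\Psi(x)-\Psi(x')|\geq d(x,x')$ for all $x,x'\in K$. It need not be continuous.

\begin{lemma}\label{lem:replace}
Let $\Psi$ be expanding, $L=\diam\Psi(K)$ and $s\leq L^{-2}$. Then for all $N\geq 1$
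$$I_N\leq J_\Psi(Ns)+Ns^2L^4 .$$
\end{lemma}

\begin{proof}
Let $y_j'=\sqrt s\,\Psi(x)+Z_j'$, with new independent standard Gaussian vectors $Z_j'$. For $0\leq j\leq N$ put
$$H_j=I(x;y_1,\ldots,y_j,y_{j+1}',\ldots,y_N').$$
Then $H_N=I_N$. The likelihood ratios of $(y_1',\ldots,y_N')$ depend only on the vector $N^{-1/2}\sum_jy_j'$, so $H_0=J_\Psi(Ns)$.

Fix $j\geq 1$ and let $w=(y_1,\ldots,y_{j-1},y_{j+1}',\ldots,y_N')$. The point $p_{j-1}$ is determined by $w$, while $Z_j$ and $Z_j'$ are independent of $(x,w)$. Let $\rho$ be the conditional law of $x$ given $w$. By \eqref{eq:chain} and Lemma \ref{lem:step},
$$H_j-H_{j-1}=I(x;y_j\,|\,w)-I(x;y_j'\,|\,w)\leq\frac s2\,\E\big[\Var_\rho\log_{p_{j-1}}-\Var_\rho\Psi\big]+s^2L^4 .$$
The expectation is non-positive by \eqref{eq:var}, because $\log_{p_{j-1}}$ is $1$-Lipschitz and $\Psi$ is expanding. Now sum over $j$.
\end{proof}

\begin{lemma}\label{lem:asymptotics}
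For every $\eta\in(0,1)$ there is an expanding map $\Psi$ such that
$$\limsup_{T\ra\infty}\Big(J_\Psi(T)-\frac m2\log\frac T{2\pi e}\Big)\leq\log|\Omega|+m\log(1+\eta).$$
\end{lemma}

\begin{proof}
Cover $K$ by finitely many open balls $B_{r_i}(z_i)$, so small that on each of them the map $(1+\eta)\log_{z_i}$ does not decrease distances. By Fubini's theorem we can choose the radii such that $\log|d(\,\cdot\,,z_i)-r_i|\in L^1(\mu)$ for every $i$. Let $i(x)$ be the first index for which $x\in B_{r_i}(z_i)$, and define
$$\Psi(x)=(1+\eta)\log_{z_{i(x)}}x+a_{i(x)} .$$
If the vectors $a_i\in\R^n$ are far enough apart, then $\Psi$ is expanding.

Let $\nu$ be the image of $\mu$ under $\Psi$. The multiplicity of $W$ is at least one, and on each of its pieces $\Psi$ is the restriction of a $(1+\eta)$-Lipschitz diffeomorphism. By the area formula $\nu$ is $m$-rectifiable, with multiplicity
\begin{equation}\label{eq:asym.1}
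\vartheta\geq(1+\eta)^{-m}|\Omega|^{-1}.
\end{equation}

Let $\delta(x)=\min\{1,\min_i|d(x,z_i)-r_i|\}$, and let $c$ and $\Lambda$ be as in Lemma \ref{lem:density}. The index $i$ is constant on $B_{\delta(x)}(x)$, so $\Psi$ is $2$-Lipschitz there. Hence for $\mu$-a.e.~$x$ and all $0<r\leq1$
\begin{equation}\label{eq:asym.2}
\nu\big(B_r(\Psi(x))\big)\geq\mu\big(B_{r\delta(x)/(2\Lambda(x))}(x)\big)\geq c\,\Big(\frac{\delta(x)}{2\Lambda(x)}\Big)^mr^m .
\end{equation}
Both $\log\delta$ and $\log\Lambda$ belong to $L^1(\mu)$.

Writing $z=\Psi(x)$, the definition of mutual information gives
$$J_\Psi(T)-\frac m2\log T=\E\big[-\log U_T(z,Z)\big],$$
where
$$U_T(z,Z)=T^{m/2}\int\exp\Big(\sqrt T\,\langle z'-z,Z\rangle-\frac T2|z'-z|^2\Big)\,d\nu(z').$$
Clearly $U_T(z,Z)\geq e^{-|Z|-1/2}\,T^{m/2}\,\nu(B_{1/\sqrt T}(z))$. By \eqref{eq:asym.2}, the functions $-\log U_T$, $T\geq1$, are therefore bounded from above by a single integrable function.

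At $\nu$-a.e.~$z$ the measure $\nu$ has an approximate tangent plane $\Pi$ with multiplicity $\vartheta(z)$, see \cite[\S11]{Simon}. Let $Z^\Pi$ be the orthogonal projection of $Z$ onto $\Pi$. At such a point,
$$\liminf_{T\ra\infty}U_T(z,Z)\geq\vartheta(z)\int_\Pi e^{\langle w,Z\rangle-|w|^2/2}\,d\ch^m(w)=\vartheta(z)\,(2\pi)^{m/2}\,e^{|Z^\Pi|^2/2}.$$
Since $\E|Z^\Pi|^2=m$, the claim follows from Fatou's lemma and \eqref{eq:asym.1}.
\end{proof}

\section{The isoperimetric inequality}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $V\neq0$. Fix $\eps,\eta\in(0,1)$. Choose $\Omega$ by Lemma \ref{lem:piece}, rescale so that \eqref{eq:normalisation} holds, and choose $\Psi$ by Lemma \ref{lem:asymptotics}. Let $L=\diam\Psi(K)\geq\diam K$.

Given $T>0$, we run the scheme of \S\ref{sec:loc} with step size $s=T/N$, where $N\geq TL^2$. By \eqref{eq:rate}, Proposition \ref{prop:error} and Lemma \ref{lem:replace},
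$$\frac s2\sum_{j=1}^{N-1}\Phi(js)-Ns^2L^4\leq I_N\leq J_\Psi(T)+Ns^2L^4 .$$
Letting $N\ra\infty$ gives
\begin{equation}\label{eq:proof.1}
\frac12\int_0^T\Phi(t)\,dt\leq J_\Psi(T).
\end{equation}
By \eqref{eq:Phi} we have $dt=(2\lambda+m+2)\,d\lambda$ and $\lambda(T)^2/T\ra1$. Thus, as $T\ra\infty$,
\begin{equation*}
\begin{split}
\frac12\int_0^T\Phi(t)\,dt&=\frac m{2(m+1)}\int_0^{\lambda(T)}\Big(\frac m{\lambda+1}+\frac{m+2}{\lambda+m+2}\Big)\,d\lambda\\
&=\frac m2\log T-\frac{m(m+2)}{2(m+1)}\log(m+2)+o(1).
\end{split}
\end{equation*}
We insert this in \eqref{eq:proof.1}, apply Lemma \ref{lem:asymptotics}, and let $\eta\ra0$. The result is
$$\log|\Omega|\geq\frac m2\log(2\pi e)-\frac{m(m+2)}{2(m+1)}\log(m+2)=\log(c_m\omega_m).$$
By Lemma \ref{lem:piece} and \eqref{eq:normalisation},
$$\cR(M)\geq\cR(\Omega)=\frac m{1+2\eps}\,|\Omega|^{1/m}\geq\frac m{1+2\eps}\,(c_m\omega_m)^{1/m}.$$
The left hand side is scale invariant, so letting $\eps\ra0$ proves \eqref{eq:main}. The inequality in \eqref{eq:cm} is proved in \S\ref{sec:constant}.

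Finally, a compact immersed submanifold $\Sigma$ induces an integral varifold $V$ with $\|V\|(M)=|\Sigma|$. The divergence theorem gives $\|\delta V\|(M)\leq|\partial\Sigma|+\int_\Sigma|\bfH|$, and \eqref{eq:main.smooth} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sobolev}]
Almost every $\ell>0$ is a regular value of both $f$ and $f|_{\partial\Sigma}$. For such $\ell$, Theorem \ref{thm:main} applied to the varifold induced by $\Sigma_\ell=\{f>\ell\}$ gives
\begin{equation}\label{eq:levels}
\ch^{m-1}(\{f=\ell\})+\ch^{m-1}(\Sigma_\ell\cap\partial\Sigma)+\int_{\Sigma_\ell}|\bfH|\geq m\,(c_m\omega_m)^{1/m}\,|\Sigma_\ell|^{\frac{m-1}m}.
\end{equation}
We integrate over $\ell$. The coarea formula on the left and Minkowski's inequality on the right yield \eqref{eq:sobolev}.

If $\bfH=0$ and $f$ vanishes on $\partial\Sigma$, then \eqref{eq:levels} reads
$$\ch^{m-1}(\{f=\ell\})\geq c_m^{1/m}\,\ch^{m-1}(\partial\{f^*>\ell\}).$$
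The usual proof of the P\'olya-Szeg\H{o} inequality, by the coarea formula and H\"older's inequality as in \cite{Talenti}, now gives \eqref{eq:PS}.
\end{proof}

\appendix

\section{}

\subsection{Non-optimal isoperimetric inequality}
In \S\ref{sec:piece} we used a lower bound for $\cR$, which is allowed to depend on $M$ and $K$.

\begin{lemma}\label{lem:allard}
There is $C=C(M,K,m)$ such that $|E|^{(m-1)/m}\leq C\,P(E)$ for all Borel sets $E\subset M$.
\end{lemma}

\begin{proof}
Embed a neighbourhood of $K$ isometrically into a Euclidean space. There the first variation of $V\res E$ has total mass at most $P(E)+C|E|$, where $C$ depends on the second fundamental form of the embedding along $K$. By Allard's isoperimetric inequality \cite[7.1]{Allard}, every compactly supported Euclidean $m$-varifold $V'$ with density at least one almost everywhere satisfies $\|V'\|^{(m-1)/m}\leq C\|\delta V'\|$, in terms of total masses. Hence
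$$|E|^{\frac{m-1}m}\leq C\big(P(E)+|E|\big).$$
Testing the first variation with the gradient of $\frac12d(\,\cdot\,,p)^2$ for some $p\in K$, and using \eqref{eq:hess}, we also have $m|E|\leq P(E)\diam K$.
\end{proof}

\subsection{Lower density bounds}
Let $W$, $\mu$ and $\sigma$ be as in \S\ref{sec:piece}.

\begin{lemma}\label{lem:density}
There are $c>0$ and a function $\Lambda:K\ra[1,\infty]$ with $\log\Lambda\in L^1(\mu)$, such that for $\mu$-a.e.~$x$
$$\mu(B_r(x))\geq c\,r^m\qquad\text{for all }0<r\leq1/\Lambda(x).$$
\end{lemma}

\begin{proof}
Choose $r_0\in(0,1]$ such that Besicovitch's covering theorem holds for balls of radius at most $r_0$ centred in $K$, see \cite[2.8.9 and 2.8.14]{Federer}. For $x\in\spt\mu$ let
$$\Lambda(x)=\max\Big\{\frac1{r_0},\ \sup_{0<r\leq r_0}\frac{\sigma(\overline B_r(x))}{\mu(\overline B_r(x))}\Big\}.$$
The covering theorem gives $\mu(\{\Lambda>a\})\leq C\sigma(M)/a$ for $a>1/r_0$. So $\log\Lambda$ is integrable.

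At $\mu$-a.e.~$x$, the number $\Lambda(x)$ is finite and $\|W\|$ has density at least one. Fix such a point and let $\rho=d(\,\cdot\,,x)$. Let $\varphi\geq0$ be smooth, non-increasing and constant near $0$. By \eqref{eq:hess},
$$\Div_W\big(\varphi(\rho)\rho\nabla\rho\big)\geq m\varphi(\rho)+\rho\,\varphi'(\rho).$$
As in the Euclidean monotonicity formula \cite[\S17]{Simon}, \eqref{eq:div} then shows that $\psi(r)=\mu(\overline B_r(x))$ satisfies
$$m\psi(r)-r\psi'(r)\leq r\,\sigma(\overline B_r(x))\leq\Lambda(x)\,r\,\psi(r)$$
on $(0,r_0)$, in the sense of distributions. Thus $e^{\Lambda(x)r}r^{-m}\psi(r)$ is non-decreasing there. Its limit at $r=0$ is at least $\omega_m/|\Omega|$, so the claim holds with $c=\omega_m/(e|\Omega|)$.
\end{proof}

\subsection{The constant}\label{sec:constant}
Let $z=(m+2)/2$, so that $\omega_m=\pi^{m/2}/\Gamma(z)$. Since
$$\frac{m(m+2)}{2(m+1)}=z-\frac12-\frac1{2(m+1)},$$
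the definition of $c_m$ can be written as
$$c_m=(2e)^{z-1}\,\Gamma(z)\,(2z)^{\frac12-z}\,(m+2)^{\frac1{2(m+1)}}.$$
Stirling's inequality $\Gamma(z)>\sqrt{2\pi}\,z^{z-1/2}e^{-z}$ gives
\begin{equation}\label{eq:stirling}
c_m>\frac{\sqrt\pi}e\,(m+2)^{\frac1{2(m+1)}}>\frac{\sqrt\pi}e .
\end{equation}
As $\log(\sqrt\pi/e)>-0.43$, we get $c_m^{1/m}>1-0.43/m$, which exceeds $0.92$ for $m\geq6$. For $m=3,4,5$ the first inequality in \eqref{eq:stirling} gives $c_m>0.79,\ 0.77,\ 0.76$ respectively, and $c_2=2e\cdot4^{-4/3}>0.856$. In each of these cases $c_m^{1/m}>0.92$ as well.

\end{document}
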